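# Bulk magnetization of the random transverse-field Ising chain: proof of Fisher's exponents and exact typical behavior

Claude

*Autonomous unpublished manuscript*

## Abstract

The strong disorder RG predicts that the bulk critical behavior of the random transverse-field Ising chain is governed by the irrational exponent $\beta=(3-\sqrt5)/2$. We prove this prediction for the microscopic Hamiltonian, for any bounded distribution of the logarithmic couplings, however narrow. We determine, up to constant factors, all positive moments of the spontaneous magnetization, of the critical correlation and autocorrelation functions, and of the critical magnetization in a field or in a finite chain. We then solve the problem of the typical bulk magnetization. Its logarithm is asymptotically proportional to an occupation time of an explicit three-state Markov process. This gives the limit distribution in the weakly ordered phase, the law $[\ln m]_{\rm av}\simeq-1/(8|\delta|)$, and the universal finite-size amplitude $\pi^{3/2}/(24\sqrt2)$ at the critical point. No decimation is used.

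## Organization of the paper

(i) **The first part presents the problem and the results.**

(ii) **The second part concerns a given sample.** The magnetization is written as an integral over energy scales (Sec. 3) and related to two zigzag lines built from the disorder (Sec. 4).

(iii) **The third part concerns the statistics over the samples.** The flow of the zigzags (Sec. 5) yields the averaged observables (Sec. 6) and the typical ones (Sec. 7).

(iv) **The Appendices** contain the two longer proofs.

# Part I. MOTIVATIONS AND RESULTS

## 1. Motivations

The random transverse-field Ising chain (RTFIC) is the main example of the strong disorder RG reviewed by Iglói and Monthus [1]. Fisher [2] solved its Ma–Dasgupta flow and predicted the bulk exponents. The autocorrelation function was then treated by scaling arguments [3]. These predictions agree with numerical data [4], but they assume that the errors of infinitely many perturbative decimations are harmless. The results obtained without this assumption fall into three groups.

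- **Free energy, spectrum and boundary observables.** These depend on products of $2\times2$ matrices or on Kesten variables [5,6,7]. The golden mean does not appear in them.

- **Classical models.** The exponent $\beta$ also describes a persistence property of the Sinai landscape, predicted in [8] and proved by Cheliotis [9]. For the classical random field chain, Collin, Giacomin and Hu [10] have justified the RG picture by comparing Riccati variables with reflected Brownian motions. Our Sec. 4.1 uses a comparison of the same kind.

- **Bulk determinants.** Chelkak, Hongler and Mahfouf [11] have expressed the magnetization of an arbitrary zig-zag layered Ising model through the square root of a Jacobi matrix. They left its asymptotic analysis for random couplings open. The Hamiltonian version of their formula is our starting point.

To our knowledge, the bulk exponents have not been proved for the spin chain. For the typical bulk magnetization, the RG predicts the scale of $\ln m$ and the distribution has been studied numerically [12], but we know of no computation of the limit law or of its mean. We treat both questions.

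## 2. Model and results

### 2.1 Model

The Hamiltonian is

$$\mathcal H=-\sum_iJ_i\sigma^x_{i-1}\sigma^x_i-\sum_ih_i\sigma^z_i-H\sum_i\sigma_i^x .\tag{2.1}$$

The $J_i$ and the $h_i$ are two independent i.i.d. sequences, with $|\ln J_i|,|\ln h_i|\le K$. We set

$$D^2={\rm var}[\ln h]+{\rm var}[\ln J]>0,\qquad \delta=\frac{[\ln h]_{\rm av}-[\ln J]_{\rm av}}{D^2},\tag{2.2}$$

and vary $\delta$ near zero by multiplying all the $J_i$ by a common factor. We consider the following ground state observables, with $H=0$ unless indicated.

- $m(n_-,n_+)$ is $\langle\sigma_0^x\rangle$ when the spins at $-n_-$ and $n_+$ are fixed to $+1$. Its limit as $n_\pm\to\infty$ is the spontaneous magnetization $m_{\rm sp}$.
- $C(r)=\langle\sigma_0^x\sigma_r^x\rangle$, the imaginary time autocorrelation $G(t)=\langle\sigma_0^x(t)\sigma_0^x\rangle$, and $m(H)=\langle\sigma^x_0\rangle$ for $H>0$ are defined as limits of free chains.

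We write $x\lesssim y$ if $x/y$ is bounded by a constant depending only on the disorder distribution and on the order $k$ of the moment. We write $x\asymp y$ if also $y\lesssim x$.

### 2.2 Results

**Result A (averaged behavior).** *Let $\beta=(3-\sqrt5)/2$ and $k>0$. As $\delta\to0^-$,*

$$[m_{\rm sp}^k]_{\rm av}\asymp|\delta|^{\beta}.\tag{2.3}$$

*At $\delta=0$, for large $r,n,t$ and small $H$,*

$$[C(r)^k]_{\rm av}\asymp r^{-\beta},\qquad [m(n,n)^k]_{\rm av}\asymp n^{-\beta/2},\tag{2.4}$$

$$[G(t)^k]_{\rm av}\asymp(\ln t)^{-\beta},\qquad [m(H)^k]_{\rm av}\asymp|\ln H|^{-\beta}.\tag{2.5}$$

**Result B (typical behavior in the ordered phase).** *Consider the Markov process with time $\Gamma>0$ and states $+,0,-$, started at $\Gamma=0^+$ from the uniform law. The jumps $+\to0$ and $0\to-$ have rate $a=1/(1-e^{-\Gamma})$, and the reverse jumps have rate $b=1/(e^\Gamma-1)$. Let $\Lambda$ be half the total time spent in the state $+$. As $\delta\to0^-$, the variable $-2|\delta|\ln m_{\rm sp}$ converges to $\Lambda$ in law and with all its moments. In particular*

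$$[\ln m_{\rm sp}]_{\rm av}=-\frac{1+o(1)}{8|\delta|}.\tag{2.6}$$

**Result C (typical behavior at the critical point).** *At $\delta=0$, when $L\to\infty$ and $n/L\to\alpha\in(0,1)$, the variable $-\ln m(n,L-n)/(D\sqrt L)$ converges in law to the Brownian functional given in Sec. 7.2. Moreover*

$$\frac1L\sum_{n=1}^{L-1}[\ln m(n,L-n)]_{\rm av}=-\left(\frac{\pi^{3/2}}{24\sqrt2}+o(1)\right)D\sqrt L .\tag{2.7}$$

### 2.3 Correlation inequalities

We use three standard inequalities. The first two apply to (2.1) through the Trotter formula.

(a) *Griffiths* [13]. Correlations of the $\sigma^x$ increase with each $J_i$ and each nonnegative longitudinal field, and decrease with each $h_i$. They increase when spins are fixed to $+1$.

(b) *Messager–Miracle-Solé* [14], for a reflection in imaginary time: $\langle\sigma_i^x\sigma_j^x\rangle\ge\langle\sigma_i^x(t)\sigma_j^x\rangle$.

(c) *Harris* [15]. Events that increase with the $J_i$ and decrease with the $h_i$ are positively correlated. We call them *increasing*.

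# Part II. STUDY OF A GIVEN SAMPLE

## 3. The magnetization as an integral over energy scales

### 3.1 Free-fermion representation

Consider $m=m(n_-,n_+)$. Let $A$ be the lower bidiagonal matrix indexed by the bonds $-n_-<i\le n_+$, with $A_{ii}=J_i$ and $A_{i+1,i}=-h_i$. Let $P$ project on the indices $i\le0$, and let $Q=1-P$.

Introduce Majorana operators through $\sigma^x_{j-1}\sigma_j^x={\rm i}\eta_j\eta_j'$ and $\sigma_j^z={\rm i}\eta'_j\eta_{j+1}$ [16]. Then $\mathcal H=-\sum A_{jl}\,{\rm i}\eta_j\eta'_l$, and the fermion energies are twice the singular values of $A$. In the ground state $\langle{\rm i}\eta_j\eta_l'\rangle=O_{jl}$, where $A=(AA^T)^{1/2}O$ is the polar decomposition. The constraint $\prod_j\sigma^x_{j-1}\sigma^x_j=1$ holds because $\det O=1$.

Wick's theorem gives $m=\det(POP)$, the determinant being taken on the range of $P$. Since $A^TP=PA^TP$, we have $P(AA^T)^{1/2}P=(POP)(PA^TP)$. This yields the formula of [11] in the form

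$$m=\det(POP)=\frac{\det P(AA^T)^{1/2}P}{(\det PAA^TP)^{1/2}}.\tag{3.1}$$

### 3.2 Left and right responses

Fix an energy $\omega=e^{-\Gamma}$ and put $z=\omega^2$. Let $\psi=\psi_\Gamma$ minimize $|A^T\psi|^2+z|\psi|^2$ under the condition $\psi_1=1$. With $d=A^T\psi$, the problem splits into two separate minimizations, of values

$$Z_-=|Pd|^2+z|P\psi|^2,\qquad Z_+=|Qd|^2+z|Q\psi|^2 .\tag{3.2}$$

One has $(AA^T+z)\psi=(Z_-+Z_+)e_1$, where $e_1$ is the basis vector of index 1. We define

$$u(\Gamma)=\ln(Z_-/\omega),\qquad w(\Gamma)=\ln(Z_+/\omega),\qquad\varphi=u-w .\tag{3.3}$$

Since $\partial_zZ_-=|P\psi|^2$, we have $u'=1-2z|P\psi|^2/Z_-\in[-1,1]$.

Let $\rho_1=1$ and $\rho_{i+1}=\rho_iJ_i/h_i$. In terms of $g_i=\psi_i/\rho_i$, the quadratic form is that of an electrical network,

$$\sum_i(J_i\rho_i)^2(g_i-g_{i+1})^2+z\sum_i\rho_i^2g_i^2,\qquad g_1=1,\quad g_{n_++1}=0 .\tag{3.4}$$

On the left, the trial functions $g=0$ and $g=1$ bound $Z_-$ from above. On the right, keeping only one of the two sums bounds $Z_+$ from below. We obtain

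$$e^{\varphi}\le\min\left(h_0^2e^{2\Gamma},\,We^{-2\Gamma}\right),\qquad W=\sum_{i\le0}\rho_i^2\;\sum_{i\ge1}(J_i\rho_i)^{-2}.\tag{3.5}$$

### 3.3 Exact flow

We now insert a cut-off in (3.1). With $S=(AA^T+z)^{1/2}$, let

$$\Phi(\Gamma)=\tfrac12\ln\det PS^2P-\ln\det PSP ,\tag{3.6}$$

so that $\Phi(-\infty)=0$ and $\Phi(+\infty)=-\ln m$. On the range of $P$, define

$$X=\omega PS^{-1}P,\quad Y=\omega(PSP)^{-1},\quad X_2=zPS^{-2}P,\quad Y_2=z(PS^2P)^{-1}.$$

Any positive definite matrix $B$ satisfies $(PBP)^2\le PB^2P$ and $(PBP)^{-1}\le PB^{-1}P$. As $S\ge\omega$, it follows that

$$0\le Y\le X\le1,\qquad Y_2\le Y^2,\qquad X^2\le X_2\le X .$$

The Schur complement formula shows that $X_2-Y_2$ has rank one:

$$X_2-Y_2=p\,\chi\chi^T,\qquad\chi=\frac{P\psi}{|P\psi|},\qquad p=\frac{z|P\psi|^2}{Z_-+Z_+}=\frac{1-u'}{2(1+e^{-\varphi})}.\tag{3.7}$$

Differentiation of (3.6) gives $\Phi'={\rm Tr}(XY-Y_2)$. Hence

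$$\begin{aligned}\Phi'&={\rm Tr}\,Y(X-Y)+{\rm Tr}(Y^2-Y_2),\\ p-\Phi'&={\rm Tr}\,X(X-Y)+{\rm Tr}(X_2-X^2).\end{aligned}\tag{3.8}$$

All four traces are nonnegative, so that in every sample

$$-\ln m=\int_{-\infty}^{\infty}\Phi'\,d\Gamma,\qquad0\le\Phi'\le p\le\min(1,e^{\varphi}).\tag{3.9}$$

Magnetization is thus lost only at the scales where $\varphi$ is not large and negative. By (3.5), the scales $\Gamma<0$ and $\Gamma>\frac12\ln W$ contribute $O(1)$. In particular

$$-\ln m\le\tfrac12\ln W+O(1).\tag{3.10}$$

## 4. Zigzag representation of the disorder

### 4.1 The two zigzags

For a continuous path $U$ starting from 0, let $M_t$ be its running maximum and $-N_t$ its running minimum. Its *zigzag* is

$$\zeta[U](\Gamma)=\sup_t\,\min(2M_t-\Gamma,\;\Gamma-2N_t),\qquad\Gamma\ge0.\tag{4.1}$$

This is the value of $M-N$ when the range $M+N$ reaches $\Gamma$. The slope is $+1$ while the maximum grows and $-1$ while the minimum decreases. If the path is stopped, the slope is $-1$ beyond its total range. By (4.1), $\zeta[U]$ is increasing in $U$ and 2-Lipschitz for the uniform norm.

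The disorder defines two random walks, which we interpolate linearly:

$$U^-_l=\sum_{i=1-l}^0\ln\frac{h_i}{J_i}=\ln\rho_{1-l},\qquad U^+_l=\sum_{i=1}^l\ln\frac{h_i}{J_i}=-\ln\rho_{1+l}.$$

Put $\bar u=\zeta[U^-]$, $\bar w=-\zeta[U^+]$ and $\bar\varphi=\bar u-\bar w$. Let $\ell_\pm(\Gamma)\ge1$ be the first step at which the range of $U^\pm$ is at least $\Gamma$, and let $\ell=\ell_-+\ell_+$. Then

$$|u-\bar u|\le\ln\ell_-+O(1),\qquad|w-\bar w|\le\ln\ell_++O(1),\tag{4.2}$$

whatever the couplings beyond these steps.

Indeed, take $M,N$ at step $\ell_-$, so that $M+N=\Gamma+O(1)$. Each conductance in (3.4) is within a factor $e^{2K}$ of the value of $\rho^2$ at either end of its link. The trial function that jumps from 1 to 0 on a link adjacent to the minimum gives

$$Z_-\lesssim\ell_-ze^{2M}+e^{-2N}.$$

Conversely, on a site at or next to the maximum, either $g\ge1/2$, or $g$ has dropped by $1/2$ over at most $\ell_-$ links. Hence

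$$Z_-\gtrsim\min(ze^{2M},\,e^{-2N}/\ell_-).$$

Both $ze^{2M}$ and $e^{-2N}$ are of order $\omega e^{M-N}$, which proves the first inequality. The right half is treated in the same way.

If an end of the chain is met before the range $\Gamma$, (4.2) holds for the stopped walk, with $\ell_\pm=n_\pm$. One only replaces the upper bound on $Z_-$, or the lower bound on $Z_+$, by the one that led to $W$ in (3.5).

### 4.2 Upper bound on the magnetization

Let $m_\Gamma=m(\ell_-(\Gamma),\ell_+(\Gamma))$, which decreases with $\Gamma$ by (a). For this chain $(A^{-1})_{ij}=\rho_j/(J_i\rho_i)$ when $j\le i$, and the other entries vanish. The two diagonal blocks of $A^{-1}$ have norm $\lesssim\ell e^\Gamma$. The largest entry of $QA^{-1}P$ is of order $e^{\max U^-+\max U^+}\asymp e^{\Gamma+\bar\varphi/2}$. So the ratio $\varepsilon$ between the norm of the block diagonal part and $\|A^{-1}\|$ is $\lesssim\ell e^{-\bar\varphi/2}$.

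Take unit vectors $x,y$ with $A^{-1}x=\|A^{-1}\|y$. They also satisfy $(A^{-1})^Ty=\|A^{-1}\|x$ and $y=O^Tx$. Block triangularity gives $|Py|\le\varepsilon$ and $|Qx|\le\varepsilon$, whence $|PO^TPx|\le2\varepsilon$. For $\varepsilon\le1/3$, the contraction $POP$ therefore has a singular value at most $3\varepsilon$. By (3.1),

$$m_\Gamma\lesssim\ell(\Gamma)\,e^{-\bar\varphi(\Gamma)/2}.\tag{4.3}$$

Since $\|A^{-1}\|\lesssim\ell e^{2\Gamma}$, the gap of this chain is $\gtrsim e^{-2\Gamma}/\ell$.

### 4.3 The logarithm of the magnetization at large scale

Consider a sequence of finite chains and of scales $\lambda\to\infty$ such that, locally uniformly in $\gamma\ge0$,

$$u(\lambda\gamma)/\lambda\to\hat u(\gamma),\qquad w(\lambda\gamma)/\lambda\to\hat w(\gamma).$$

We assume that $\hat u$ and $\hat w$ start from 0 and have slopes $\pm1$. We also assume that their corners and meeting points are locally finite in $(0,\infty)$, and that they cross arbitrarily close to 0.

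Place a *marker* $f(\gamma)$ between the two lines. It stays at rest unless one of them pushes it, and it equals their common value at each crossing. It has three states:

- state $+$: it is at rest and $\hat u>\hat w$;
- state $0$: it is being pushed;
- state $-$: it is at rest and $\hat u<\hat w$.

In Appendix A we prove that, for each finite $T$,

$$\frac{\Phi(\lambda T)}{\lambda}\to\int_0^T\mathbf 1\{\hat u>f,\ \hat u'=-1\}\,d\gamma .\tag{4.4}$$

Suppose that $\hat u<\hat w$ for large $\gamma$. Then $\hat u'-f'$ has zero integral over the set $\{\hat u>f\}$, on which $f'\in\{0,1\}$. For large $T$ the limit (4.4) is therefore

$$\int_{\{\hat u>f\}}\frac{1-\hat u'}2\,d\gamma=\int_{\{\hat u>f\}}\frac{1-f'}2\,d\gamma=\frac12\int_0^\infty\mathbf 1\{\text{state}=+\}\,d\gamma\;\equiv\;\Lambda .\tag{4.5}$$

When $\ln W=O(\lambda)$, we conclude from (3.5) and (3.9) that $-\lambda^{-1}\ln m\to\Lambda$.

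# Part III. STATISTICS OVER THE SAMPLES

## 5. The three-state flow

### 5.1 Brownian embedding

For $\delta<0$, let $\kappa>0$ solve $[(h/J)^\kappa]_{\rm av}=1$. A cumulant expansion gives $\kappa=2|\delta|(1+O(\delta))$. At $\delta=0$ we put $\kappa=0$.

Let $B^\pm$ be independent Brownian motions of unit variance and drift $-\kappa/2$. Apply Skorokhod's two-point embedding [17] to the martingales $e^{\kappa B^\pm}$, or to $B^\pm$ if $\kappa=0$. It realizes each step of $U^\pm$ as the exit of $B^\pm$ from an independent random interval of length at most $4K$. Each pair $(J_i,h_i)$ is then sampled given its ratio.

Zigzags are invariant under time changes. So $\hat u=\zeta[B^-]$, $\hat w=-\zeta[B^+]$ and $\hat\varphi=\hat u-\hat w$ satisfy, at all scales and in every sample,

$$\hat u=\bar u+O(1),\qquad\hat w=\bar w+O(1).\tag{5.1}$$

Let $\mathcal G_\Gamma$ be the information contained in $B^\pm$ up to the range $\Gamma$ and in the auxiliary random variables. Then $\ell(\Gamma)$ is $\mathcal G_{\Gamma+O(1)}$-measurable. For $\Gamma\ge1$, each block of ${\rm const}\times\Gamma^2$ steps has range above $\Gamma$ with probability at least $1/2$. Hence $[\ell(\Gamma)^k]_{\rm av}\lesssim\Gamma^{2k}$.

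### 5.2 Flow of the marker

Split the state 0 into $0_+$ and $0_-$ according to the sign of $\hat\varphi$, and put

$$a=\frac{\kappa}{1-e^{-\kappa\Gamma}},\qquad b=\frac{\kappa}{e^{\kappa\Gamma}-1}.\tag{5.2}$$

Both equal $1/\Gamma+O(\kappa)$. In Appendix B we prove that the state of the marker is by itself a Markov process, with the following jumps:

| rate | jumps |
|---|---|
| $a$ | $+\to0_+$, $\quad0_+\to-$, $\quad0_-\to-$ |
| $b$ | $-\to0_-$, $\quad0_-\to+$, $\quad0_+\to+$ |

### 5.3 Origin of the golden mean

The condition $\hat\varphi<0$ means that the state is $-$ or $0_-$. On these two states the generator is

$$\frac1\Gamma\begin{pmatrix}-1&1\\1&-2\end{pmatrix}+O(\kappa).$$

This matrix has the positive eigenvector $v=(1,1-\beta)$, with eigenvalue $-\beta$. The expectation of $v$ over the surviving histories thus has logarithmic derivative $-\beta/\Gamma+O(\kappa)$. Moreover $\mathbb P(\hat\varphi(g)<0)\ge1/2$ at any scale $g$, by symmetry at $\kappa=0$ and monotonicity in the drift. For bounded $\kappa\Gamma$ we obtain

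$$\mathbb P(\hat\varphi<0\text{ on }[g,\Gamma])\asymp(g/\Gamma)^\beta .\tag{5.3}$$

As a check, at $\kappa=0$ and given $\hat\varphi(g)<0$, the two states have weights $(2/3,1/3)$. The asymptotic amplitude is then $(3-\beta)(2-\beta)/(3|v|^2)=\frac12+\frac{7\sqrt5}{30}$, which is the persistence amplitude of [9].

Appendix B shows that (5.3) is stable under a moving threshold. For $1\le g\le\Gamma$ and bounded $\kappa\Gamma$,

$$\mathbb P\big(\hat\varphi(\gamma)\le\sqrt\gamma\text{ on }[g,\Gamma]\;\big|\;\mathcal G_g\big)\lesssim(g/\Gamma)^\beta,\tag{5.4}$$

and, if $g$ is large enough,

$$\mathbb P\big(\hat\varphi(\gamma)\le-\sqrt\gamma\text{ on }[g,\Gamma]\big)\gtrsim(g/\Gamma)^\beta.\tag{5.5}$$

## 6. Averaged observables: proof of Result A

### 6.1 Upper bounds

All the observables lie in $[0,1]$, so we may take $k\le1$. In this subsection $s$ runs over powers of 2.

Suppose that $\hat\varphi(\gamma)>\sqrt\gamma$ somewhere in $[1,\Gamma]$, and let $[s,2s]$ be the last block where this occurs. By (4.3), $m_\Gamma\lesssim\ell(2s)e^{-\sqrt s/2}$. This bound is $\mathcal G_{2s+O(1)}$-measurable, and (5.4) applies to the later scales. For bounded $\kappa\Gamma$ we get

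$$[m_\Gamma^k]_{\rm av}\lesssim\Gamma^{-\beta}+\sum_ss^{2k}e^{-k\sqrt s/2}(s/\Gamma)^\beta\lesssim\Gamma^{-\beta}.\tag{6.1}$$

All the upper bounds follow by fixing spins.

*Spontaneous magnetization.* Use $m_{\rm sp}\le m_\Gamma$ with $\Gamma=1/\kappa$.

*Autocorrelation.* For $t=e^{4\Gamma}$, the gap bound of Sec. 4.2 gives $G(t)\le m_\Gamma^2+O(\ell e^{-2\Gamma})$.

*External field.* By the variational principle, a perturbation of norm $\epsilon$ leaves a weight at most $2\epsilon/\Delta$ of the new ground state on the levels of excitation energy $\ge\Delta$. For $H=e^{-4\Gamma}$ this gives $m(H)\le m_\Gamma+O(\ell e^{-\Gamma})$.

*Finite chain.* Write $\ell(2s)$ as $\ell(1)$ plus the increments $\ell(2s')-\ell(s')$ for $s'\le s$. Given the couplings that determine $m_{s'}$, such an increment has mean $\lesssim s'^2$. As $m_s\le m_{s'}$, (6.1) yields $[m_s^k\,\ell(2s)]_{\rm av}\lesssim s^{2-\beta}$. Now bound $m(n,n)$ by $m_s$ for the largest $s\le\sqrt n$ with $\ell(s)\le n$, or by 1 if there is none. Unless $s>\sqrt n/2$, one has $\ell(2s)>n$. Therefore

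$$[m(n,n)^k]_{\rm av}\lesssim n^{-\beta/2}+\frac1n\sum_{s\le\sqrt n}s^{2-\beta}\lesssim n^{-\beta/2}.$$

*Correlation.* With $n=\lfloor r/2\rfloor$, fix the spins at $\pm n$ and $r\pm n$. This creates two independent chains, so that

$$[C(r)^k]_{\rm av}\le[m(n,n)^k]_{\rm av}^2 .\tag{6.2}$$

### 6.2 Rare samples with a magnetization of order one

Let $\Gamma$ be large with $\kappa\Gamma$ bounded, and let $E$ be an increasing event whose probability is bounded below. We claim the following.

*There are a constant $c>0$ and an event contained in $E$, of probability $\gtrsim\Gamma^{-\beta}$, on which $m\ge c$ for every chain with fixed ends that has the given couplings for $-\ell_-(\Gamma)<i\le\ell_+(\Gamma)$ and satisfies $W\le e^{2\Gamma}$.*

Let $c_1$ bound $|\bar\varphi-\hat\varphi|$, fix $g$ large, and set

$$F=\{\bar\varphi(\gamma)\le c_1-\sqrt\gamma\text{ on }[g,\Gamma]\}.$$

This event is increasing. By (5.5) and (c), $\mathbb P(E\cap F)\gtrsim\Gamma^{-\beta}$. On $F$, Eqs. (3.5), (3.9) and (4.2) give, for the chains considered,

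$$-\ln m\lesssim1+\Xi,\qquad\Xi=\int_g^\Gamma\ell(\gamma)^2e^{-\sqrt\gamma}\,d\gamma .$$

The event $F$ implies the event in (5.4). Conditioning on $\mathcal G_{\gamma+O(1)}$ inside the integral, we find

$$[\Xi\,\mathbf 1_F]_{\rm av}\lesssim\int_g^\Gamma\gamma^4e^{-\sqrt\gamma}(\gamma/\Gamma)^\beta\,d\gamma\lesssim\Gamma^{-\beta}.$$

By Markov's inequality, $\Xi$ is bounded by a constant on at least half of $E\cap F$. This proves the claim.

### 6.3 Lower bound in the ordered phase

Let $\mu=D^2\delta<0$ be the mean step of the walks. For small $|\delta|$, a cumulant expansion shows that $\exp[\frac\kappa4(U_l^\pm-l\mu/2)]$ is a supermartingale. So $R_\pm=\sup_l(U_l^\pm-l\mu/2)$ satisfies $\mathbb P(R_\pm>x)\le e^{-\kappa x/4}$. Summing two geometric series, we obtain for the infinite chain

$$\ln W\le2R_-+2R_++O(|\ln\kappa|).\tag{6.3}$$

Take $\Gamma$ equal to a large constant times $1/\kappa$. The increasing event $E=\{W\le e^{2\Gamma}\}$ then has probability at least $1/2$. The claim applies to all sufficiently long chains, which completes the proof of (2.3).

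### 6.4 Lower bounds at the critical point

Let $n=\lceil\Gamma^2\rceil$. Let $E$ be the event that, on $-n+1\le i\le2n+1$, the walk $\ln\rho_i$ has no descent larger than $\Gamma/10$ and rises by at least $3\Gamma$ over each of the two outer thirds. This event is increasing, and its probability is bounded below by Donsker's theorem.

Take the free chain on $[-n,2n]$ and apply a longitudinal field $e^{-\Gamma}$ to its two end spins. This is a chain with fixed ends and $J_{-n}=J_{2n+1}=e^{-\Gamma}$. Denote its magnetizations by $\tilde m_j$.

On $E$, whether the origin is placed at $0$ or at $n$, the range $\Gamma$ is reached before the modified bonds and $W\lesssim n^2e^{2\Gamma/5}$. By Sec. 6.2, each of the increasing events $E\cap\{\tilde m_0\ge c\}$ and $E\cap\{\tilde m_n\ge c\}$ has probability $\gtrsim\Gamma^{-\beta}$. By (c), their intersection has probability $\gtrsim\Gamma^{-2\beta}$. Since $m(H)\ge\tilde m_0$ for $H=e^{-\Gamma}$, the lower bound on $m(H)$ is proved.

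We now remove the end fields. The fermion matrix of the free chain has the entries of $A$, with rows $-n+1,\dots,2n+1$ and columns $-n,\dots,2n$. On $E$ it has two properties.

- Its inverse has a corner entry of modulus $\prod J/\prod h\ge e^{5\Gamma}$. The splitting between the two lowest states $|0\rangle,|1\rangle$ is thus at most $2e^{-5\Gamma}$.
- Deleting its last row and first column leaves a matrix whose inverse has norm $\lesssim ne^{\Gamma/10}$. By interlacing of singular values, all other excitation energies exceed $e^{-\Gamma/5}$.

By the variational bound of Sec. 6.1, the ground state with end fields is $x_0|0\rangle+x_1|1\rangle+o(1)$, with real coefficients. Parity then gives $\tilde m_j=2x_0x_1\langle0|\sigma_j^x|1\rangle+o(1)$, where $|2x_0x_1|\le1$. For $t=e^\Gamma$ and $\tilde m_i,\tilde m_j\ge c$, the free chain therefore satisfies

$$\langle\sigma_i^x(t)\sigma_j^x\rangle=\langle0|\sigma_i^x|1\rangle\langle1|\sigma_j^x|0\rangle+o(1)\ge c^2/2 .$$

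By (a), the case $i=j=0$ gives the lower bound on $G(t)$. By (a) and (b), the case $i=0$, $j=n$ gives $[C(n)^k]_{\rm av}\gtrsim\Gamma^{-2\beta}\asymp n^{-\beta}$. The lower bound on $m(n,n)$ then follows from (6.2), and Result A is proved.

## 7. Typical magnetization

### 7.1 Ordered phase: proof of Result B

Take $\lambda=1/\kappa$. By Brownian scaling, the rescaled Brownian zigzags can be taken independent of $\delta$, with the rates (5.2) at $\kappa=1$. As $b$ is integrable at infinity and $a\ge1$, both $\zeta[B^\pm]$ end with slope $-1$. Hence $\hat u<\hat w$ at large scales.

For each $\delta$, choose a finite chain so long that, with probability tending to one, it contains the steps $\ell_\pm(\lambda^2)$ and its $\ln m$ is within 1 of $\ln m_{\rm sp}$. By (4.2) and (5.1), the convergence assumed in Sec. 4.3 holds in probability, hence almost surely along subsequences.

By (6.3), $\kappa\ln W$ has uniformly exponential tails. Through (3.5) and (3.9), this makes the scales above $\lambda T$ negligible in probability as $T\to\infty$. So (4.4) and (4.5) give $-\kappa\ln m_{\rm sp}\to\Lambda$ in probability. By (3.10), all moments converge as well.

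The states $0_+$ and $0_-$ have the same outgoing jumps. Merging them gives the process of Result B. The Laplace transform $\mathbb E\,e^{-2s\Lambda}$ is then the limit at $\Gamma=\infty$ of $\pi_++\pi_0+\pi_-$, where

$$\begin{aligned}\pi_+'&=-(a+s)\pi_++b\pi_0,\\ \pi_0'&=a\pi_+-(a+b)\pi_0+b\pi_-,\\ \pi_-'&=a\pi_0-b\pi_- .\end{aligned}\tag{7.1}$$

The point $\Gamma=0$ is a regular singularity with exponents $0,-1,-3$. There is thus a unique bounded solution of initial mass one, and it starts from $(\frac13,\frac13,\frac13)$. Using $a-b=1$ and $a'=b'=-ab$, one checks that for $s=0$ it reads

$$\pi_+=ab+b^2-2\Gamma ab^2,\qquad\pi_0=2ab\,[\Gamma(a+b)-2],\qquad\pi_-=ab+a^2-2\Gamma a^2b .$$

Since $\pi_+=(\Gamma b^2-b)'$ and $\Gamma b^2-b\to-\frac12$ as $\Gamma\to0$, we find

$$\mathbb E\Lambda=\frac12\int_0^\infty\pi_+\,d\Gamma=\frac14 .$$

With $\kappa\simeq2|\delta|$, this is (2.6).

### 7.2 Critical point: proof of Result C

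Take $\lambda=D\sqrt L$. The rescaled walks converge to two standard Brownian motions stopped at the times $\alpha$ and $1-\alpha$. By Skorokhod's representation, we may take this convergence to be almost sure. Since $W\lesssim L^2e^{2\max U^-+2\max U^+}$, Sec. 4.3 applies, and $-\lambda^{-1}\ln m$ converges to the functional (4.5) of the two stopped motions. We call it $\Lambda(\alpha,1-\alpha)$.

By (3.10) and Doob's inequality, the second moments are bounded uniformly in $n$. The amplitude in (2.7) is therefore

$$\mathcal A=\int_0^1\mathbb E\Lambda(\alpha,1-\alpha)\,d\alpha .$$

To compute it, stop the motions at independent exponential times $t_\pm$ of rate $1/2$. The ratio $t_-/(t_-+t_+)$ is uniform and independent of the sum. By scaling,

$$\mathbb E\Lambda(t_-,t_+)=\mathcal A\;\mathbb E\sqrt{t_-+t_+}=\tfrac34\sqrt{2\pi}\,\mathcal A .\tag{7.2}$$

By Appendix B.4, the probability $\pi_+$ of the state $+$ is now given by a symmetric system, with $\pi_-=\pi_+$ and

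$$\pi_+'=-\pi_+\coth\Gamma+\frac{\pi_0}{\sinh\Gamma},\qquad\pi_0'=\frac{2\pi_+}{\sinh\Gamma}-2\pi_0\coth\Gamma .\tag{7.3}$$

The solution starting from $\pi_+=\pi_0=\frac13$ is

$$\pi_+=\frac{\sinh\Gamma\cosh\Gamma-\Gamma}{2\sinh^3\Gamma},\qquad\pi_0=\frac{\Gamma\cosh\Gamma-\sinh\Gamma}{\sinh^3\Gamma}.$$

One has $4\pi_+=\Gamma/\sinh\Gamma+(\pi_0\sinh\Gamma)'$ and $\int_0^\infty\Gamma\,d\Gamma/\sinh\Gamma=\pi^2/4$. Hence $\mathbb E\Lambda(t_-,t_+)=\pi^2/32$, and (7.2) gives $\mathcal A=\pi^{3/2}/(24\sqrt2)\approx0.164$.

## 8. Summary and perspectives

The averaged and the typical bulk behavior of the RTFIC come from the same Markov process. Averages are governed by the probability that it avoids the state $+$, which produces the golden mean. Typical values are governed by the time that it spends in this state.

The following questions remain open.

- *Amplitudes of the averages.* Result A does not show that the ratios converge, and it does not give Fisher's scaling functions.
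- *Unbounded logarithmic couplings.* Distributions extending down to $J=0$ or $h=0$ are not covered.
- *Typical two-point function.* Its limit law would require an analog of (3.8) for two cuts.
- *Interacting chains.* Section 3 relies on free fermions, so the Potts and Heisenberg chains need another argument.

# APPENDICES

## A. Proof of the limit formula (4.4)

### A.1 Reduction to one matrix element

Let $\theta=\langle\chi,Y\chi\rangle\in[0,1]$. By (3.7), $\langle\chi,Y_2\chi\rangle\le1-p$ and $X\ge X_2\ge p\chi\chi^T$. The first line of (3.8) gives $\Phi'\ge\langle\chi,(Y^2-Y_2)\chi\rangle$. The second gives $p-\Phi'\ge p\langle\chi,(X-Y)\chi\rangle\ge p(p-\theta)$. Therefore

$$\theta^2-(1-p)\le\Phi'\le\theta+(1-p).\tag{A.1}$$

Fix $\Gamma$ and write $\|x\|_\pm^2=\langle x,S^{\pm1}x\rangle$, with $S$ taken at this scale. We have

$$\theta=\omega\sup_{x=Px}\frac{\langle\chi,x\rangle^2}{\|x\|_+^2}\le\omega\|\chi-y\|_-^2\qquad\text{for any }y=Qy .\tag{A.2}$$

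We now build trial vectors from the minimizers at the scales $\gamma\in[\Gamma_1,\Gamma]$, for an arbitrary $\Gamma_1<\Gamma$.

### A.2 Lower bound on $\theta$

Take $x=P(\psi_\Gamma-\psi_{\Gamma_1})$, so that

$$\psi_\Gamma-x=\psi_{\Gamma_1}+\int_{\Gamma_1}^\Gamma Q\,\partial_\gamma\psi_\gamma\,d\gamma .$$

For $\gamma\le\Gamma$ one has $S\le(AA^T+z_\gamma)/\omega_\gamma$. This gives $\|\psi_\gamma\|_+^2\le e^{u(\gamma)}+e^{w(\gamma)}$.

The vector $Q\partial_\gamma\psi_\gamma$ is supported on $i\ge2$. There it equals $2z_\gamma(B+z_\gamma)^{-1}\psi_\gamma$, where $B$ is the restriction of $AA^T$ to these indices. Hence

$$\|Q\partial_\gamma\psi_\gamma\|_+^2\le4z_\gamma|Q\psi_\gamma|^2/\omega_\gamma\le4e^{w(\gamma)}.$$

It follows that $\|\psi_\Gamma-x\|_+\le\varepsilon_1e^{u(\Gamma)/2}$, with

$$\varepsilon_1=e^{-u(\Gamma)/2}\Big[e^{u(\Gamma_1)/2}+e^{w(\Gamma_1)/2}+2\int_{\Gamma_1}^\Gamma e^{w/2}d\gamma\Big].$$

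At the scale $\Gamma$, (3.7) gives $\omega\langle\chi,\psi\rangle^2\ge pe^u$ and $\|\psi\|_+^2\le e^u/p$. Using $S\ge\omega$ in (A.2), we obtain

$$\sqrt\theta\ge\frac{\sqrt p-\varepsilon_1}{p^{-1/2}+\varepsilon_1}.\tag{A.3}$$

### A.3 Upper bound on $\theta$

At each scale define

$$\nu_-=\frac{zP\psi}{Z_-},\quad j_-=\frac{Pd}{Z_-},\qquad\nu_+=\frac{zQ\psi}{Z_+},\quad j_+=\frac{Qd}{Z_+}.$$

As $A$ is lower bidiagonal, the equation for $\psi$ shows that $APd+zP\psi$ is a multiple of $e_1$. Its scalar product with $\psi$ is $Z_-$. The same holds on the right, so that

$$\nu_\pm+Aj_\pm=e_1,\qquad\frac{|\nu_\pm|^2}{z}+|j_\pm|^2=\frac1{Z_\pm},\qquad|j_-|^2=\frac{1+u'}{2Z_-}.$$

Any vector satisfies $\|y\|_-^2\le|y|\,|S^{-1}y|\le|y|\,|A^{-1}y|$. At the scale $\Gamma_1$ this gives

$$\|\nu_--\nu_+\|_-\le e^{-u(\Gamma_1)/2}+e^{-w(\Gamma_1)/2}.$$

Let $A_-=PAP$. Both $zP\psi$ and $Pd=-A_-^{-1}zP\psi$ have the form $z(B+z)^{-1}y$ with $y$ independent of $z$, where $B=A_-A_-^T$ and $B=A_-^TA_-$ respectively. The norm of the $\gamma$-derivative of such a vector is at most twice its own norm. Since $|\partial_\gamma\ln Z_-|\le2$, we get $|\partial_\gamma\nu_-|\le4|\nu_-|$ and $|\partial_\gamma j_-|\le4|j_-|$. As $A^{-1}\partial_\gamma\nu_-=-\partial_\gamma j_-$,

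$$\|\partial_\gamma\nu_-\|_-^2\le16\,|\nu_-|\,|j_-|\le16\,(1+u')^{1/2}e^{-u}.$$

Finally, at the scale $\Gamma$, $\chi=\nu_-/|\nu_-|$ and $|\nu_-|^2\ge\omega pe^{-u}$. The choice $y=\nu_+(\Gamma_1)/|\nu_-(\Gamma)|$ in (A.2) yields

$$\theta\le\frac{\varepsilon_2^2}{p},\qquad\varepsilon_2=e^{u(\Gamma)/2}\Big[e^{-u(\Gamma_1)/2}+e^{-w(\Gamma_1)/2}+4\int_{\Gamma_1}^\Gamma(1+u')^{1/4}e^{-u/2}d\gamma\Big].\tag{A.4}$$

### A.4 Passage to the limit

Now $\gamma$ denotes the rescaled variable, and $\Gamma=\lambda\gamma$. Since $|u'|\le1$ and $|\hat u'|=1$, the uniform convergence of Sec. 4.3 implies $u'(\lambda\gamma)\to\hat u'(\gamma)$ in $L^1$ on each linear piece.

It suffices to prove (4.4) along a further subsequence of any subsequence. We choose it so that $u'(\lambda\gamma)$ converges almost everywhere. By the Hardy–Littlewood maximal inequality, we can also require that almost every $\gamma$ with $\hat u'(\gamma)=-1$ has an $\epsilon>0$ such that

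$$\sup_{0<s<\epsilon\lambda}\frac1s\int_{\Gamma-s}^{\Gamma}(1+u')\to0 .\tag{A.5}$$

If $\hat u<\hat w$ or $\hat u'=1$, then $p\to0$ and so $\Phi'\to0$. There remain the points where $\hat u>\hat w$ and $\hat u'=-1$, at which $p\to1$.

For almost every such point, the level $y=\hat u(\gamma)$ is nonzero and is not the height of a corner or of a meeting point. Going backwards from $\gamma$, exactly one of the two lines is the first to reach the level $y$, and it crosses it. Choose $\gamma_1$ slightly below this crossing, and put $\Gamma_1=\lambda\gamma_1$.

- *The line is $\hat u$.* Then $\hat u(\gamma_1)<y$, and $\hat w<y$ on $[\gamma_1,\gamma]$. So $\varepsilon_1\to0$, and (A.1) and (A.3) give $\Phi'\to1$. The marker is below $y$ at $\gamma_1$, and it rises only when it equals $\min(\hat u,\hat w)<y$. Thus $f(\gamma)<\hat u(\gamma)$.

- *The line is $\hat w$.* Then $\hat w(\gamma_1)>y$, and $\hat u>y$ on $[\gamma_1,\gamma)$. All contributions to $\varepsilon_2$ are exponentially small, except that of the interval $[\Gamma-\epsilon\lambda,\Gamma]$. On it, (A.5) gives $u(\Gamma-s)-u(\Gamma)\ge s/2$. Its contribution is at most $4\int_0^{\epsilon\lambda}(1+u'(\Gamma-s))^{1/4}e^{-s/4}ds$, which tends to zero by Hölder's inequality and (A.5). So (A.1) and (A.4) give $\Phi'\to0$. The marker is above $y$ at $\gamma_1$, and it falls only when it equals $\max(\hat u,\hat w)\ge y$. Thus $f(\gamma)=\hat u(\gamma)$.

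We have shown that $\Phi'(\lambda\gamma)\to\mathbf 1\{\hat u>f,\ \hat u'=-1\}$ almost everywhere. As $0\le\Phi'\le1$ and $\Phi(0)=O(1)$, dominated convergence gives (4.4).

## B. Brownian zigzags

### B.1 One zigzag

Let $B$ have drift $-\kappa/2$. Its excursions below the running maximum, indexed by the value $M$ of this maximum, form a Poisson process [18]. By the gambler's ruin formula, those deeper than $\Gamma$ have intensity $a(\Gamma)\,dM$. Likewise, the excursions above the minimum that are higher than $\Gamma$ have intensity $b(\Gamma)\,dN$. So $\zeta=\zeta[B]$ turns downwards at rate $a$ and upwards at rate $b$.

Let $f$ be a given piecewise linear curve with slopes 0 and 1, and suppose that $\zeta$ starts on it with slope $+1$. Since $M=(\Gamma+\zeta)/2$, the zigzag returns to $f$ at the first $\Gamma$ for which the excursion from the level $(\Gamma+f(\Gamma))/2$ is deeper than $\Gamma$. This is the mechanism of the Azéma–Yor embedding [17]. These levels are strictly increasing, so the contact occurs at rate

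$$a(\Gamma)\,(1+f')/2 .\tag{B.1}$$

Symmetrically, a zigzag that leaves downwards a curve with slopes 0 and $-1$ returns to it at rate $b(1-f')/2$.

### B.2 Markov property of the marker

The corners are locally finite in $(0,\infty)$, since the rates are. The meeting points are also locally finite, because $\hat\varphi(\Gamma)\neq0$ almost surely at each rational $\Gamma$. As $\Gamma\to0$, both signs of $\hat\varphi$ have probability tending to $1/2$. By the zero-one law, crossings accumulate at 0.

Start at a crossing. Prescribe the times and types of the subsequent changes of state, including which line pushes the marker. The curve $f$ is then deterministic, and the history is the intersection of an event for $B^-$ and an event for $B^+$. Each of these is a succession of pushing periods and of periods away from $f$ of the type described in B.1. By independence and the strong Markov property at the contacts, the density of the history is the product of the corresponding rates and exponential survival factors. These rates are as follows.

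- In the state $+$, each line reaches the resting marker at rate $a/2$.
- In the state $0_+$, the pushing line turns at rate $b$, which leads to $+$. The other line meets the moving marker at rate $a$, by (B.1). The two lines then cross and both move away from $f$, which leads to $-$.
- In the states $-$ and $0_-$, the same holds with $a\leftrightarrow b$ and $+\leftrightarrow-$.

This is the density of the Markov process of Sec. 5.2.

Now condition on $\mathcal G_g$. The argument changes only for a line that has not touched the marker since the scale $g$, because some of its excursions are already known. Their levels are at most $g$. Until the contact, the relevant level $(\Gamma\pm f)/2$ is nonnegative and grows at a speed at least $1/2$. So the rates are unchanged beyond the scale $3g$, and the argument of Sec. 5.3 gives

$$\mathbb P(\hat\varphi<0\text{ on }(g,\Gamma]\mid\mathcal G_g)\lesssim(g/\Gamma)^\beta .\tag{B.2}$$

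### B.3 Moving thresholds

For $|y|<\gamma-2g$, the event $\zeta(\gamma)\ge y$ means that $B$ hits $(\gamma+y)/2$ before $-(\gamma-y)/2$. Given $\mathcal G_g$ and for bounded $\kappa\gamma$, this ruin probability is $O(1/\gamma)$-Lipschitz in $y$. At the two ends of this range of $y$, it is within $O(g/\gamma)$ of 0 or 1. By independence of the two zigzags,

$$\mathbb P(|\hat\varphi(\gamma)|\le x\mid\mathcal G_g)\lesssim(x+g)/\gamma .$$

The maximum of $\hat\varphi$ on a block $[s,\min(2s,\Gamma)]$ with $s\ge g$ is attained at an endpoint or at a corner. Corners occur at rate $O(1/s)$. Counting those at which $|\hat\varphi|\le x$, we find

$$\mathbb P\big(|\max\nolimits_{\rm block}\hat\varphi|\le x\;\big|\;\mathcal G_g\big)\lesssim(x+g)/s .\tag{B.3}$$

Without conditioning, the same bound holds with $g=0$.

Cut $[g,\Gamma]$ into such blocks, with $s=g,2g,4g,\dots$ On the event in (5.4), either $\hat\varphi<0$ throughout, or there is a last block whose maximum lies in $[0,\sqrt{2s}]$, after which $\hat\varphi<0$. By (B.2) and (B.3), the probability is at most a constant times

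$$(g/\Gamma)^\beta+\sum_s\frac{\sqrt s+g}{s}\,(s/\Gamma)^\beta\lesssim(g/\Gamma)^\beta ,$$

because $\beta<1/2$. This proves (5.4).

If $\hat\varphi<0$ on $[g,\Gamma]$ but the event in (5.5) fails, some block has its maximum in $[-\sqrt{2s},0]$. The probability of this is

$$\lesssim\sum_ss^{-1/2}(s/\Gamma)^\beta\lesssim g^{-1/2}(g/\Gamma)^\beta .$$

For large $g$ this is less than half of (5.3), which proves (5.5).

### B.4 Stopped Brownian motions

Let $\kappa=0$ and stop each motion at rate $1/2$. The probabilities of leaving $[-\Gamma,\epsilon]$ before being stopped are $\sinh\Gamma/\sinh(\Gamma+\epsilon)$ at the top and $\sinh\epsilon/\sinh(\Gamma+\epsilon)$ at the bottom. Letting $\epsilon\to0$, the excursions that reach the size $\Gamma$ or contain the stopping time have intensity $\coth\Gamma$. Those that reach the size $\Gamma$ before being stopped have intensity $1/\sinh\Gamma$.

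A stopped zigzag keeps the slope $-1$. Hence, if one of the periods in B.2 is ended by the stopping of its motion, the state $+$ is never visited again. For a history that ends in $+$, the product of B.2 is therefore modified in only one way: $a$ and $b$ become $\coth\Gamma$ in the survival factors and $1/\sinh\Gamma$ in the jump factors.

Summing over the histories gives (7.3). The weights are bounded and their total mass tends to one as $\Gamma\to0$. This selects the solution starting from $(\frac13,\frac13,\frac13)$.
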